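# Curvature Aided Laplacian Solvers with Polylogarithmic Communication Overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to polylogarithmic factors, how many communication rounds a network needs to solve a linear system in its own weighted Laplacian. We consider $n$ agents that exchange $O(\log n)$ bits per edge per round. Existing solvers exceed the known lower bounds by a factor $n^{o(1)}$, and we reduce this factor to $\mathrm{polylog}(n)$. Intermediate edge variables confine the curvature of the problem to a diagonal matrix, which is inverted without communication. The coupling between edges is handled by a shortest-path routing, in a norm that the agents calibrate to the instance. The resulting randomized algorithm reaches accuracy $\varepsilon$ in $\tilde O((\sqrt n+D)\log(1/\varepsilon))$ rounds on every network of diameter $D$, and in $\tilde O(D\log(1/\varepsilon))$ rounds on networks that exclude a fixed minor. When the topology is known in advance, it is optimal on every network up to polylogarithmic factors, for any inverse-polynomial accuracy.

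## I. Introduction

Estimation from relative measurements, the analysis of resistive networks, and Newton methods for flow control all lead to the same computational task. The agents are the nodes of a connected graph $G$ with $n$ nodes, $m$ edges and hop diameter $D$, and they must solve

$$
\underset{x}{\text{minimize}}\quad \frac12\sum_{e=(i,j)}w_e(x_i-x_j)^2-\sum_i b_ix_i, \tag{1}
$$

where $w_e>0$ and $\sum_i b_i=0$. Agent $i$ knows $b_i$ and its incident weights, and must output $x_i$. The optimality condition is a linear system in the weighted Laplacian of $G$. We count rounds in the CONGEST model [2], in which each edge carries $O(\log n)$ bits per round and local computation is free.

Iterative methods are the simplest option for (1). Examples are gradient iterations, Chebyshev acceleration as used for gossip in [3], and truncated series for the inverse Laplacian [4]. They need only exchanges between neighbors. However, their guarantees are polynomial in a condition number, which depends on both the topology and the spread of the weights.

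Sparsification and elimination remove this dependence, and give sequential and parallel solvers with polylogarithmic overhead [5], [6]. They are difficult to distribute, because elimination creates edges that the network does not have. Forster et al. [7] overcame this difficulty with a recursion on graph minors. They obtained $n^{o(1)}(\sqrt n+D)\log(1/\varepsilon)$ rounds and proved a lower bound of $\tilde\Omega(\sqrt n+D)$. Anagnostides et al. [8] refined both results in terms of the shortcut quality $\mathrm{SQ}(G)$. They proved a lower bound of $\tilde\Omega(\mathrm{SQ}(G))$ on every network, and an upper bound of $n^{o(1)}\mathrm{SQ}(G)\log(1/\varepsilon)$ for known topologies. To our knowledge, these are the best bounds available. They leave open whether the factor $n^{o(1)}$ can be made polylogarithmic, even on planar networks.

A similar gap for approximate shortest paths [9] was closed by Rozhoň et al. [10]. Their main tool is a linear routing scheme that is nearly optimal for a weighted $\ell_1$ cost. Problem (1) corresponds to a weighted $\ell_2$ cost, for which such a routing can be polynomially suboptimal.

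We bridge the two costs with a design principle from Li, Voulgaris, Stipanović and Freris [1]. In consensus optimization, they use intermediate edge variables to obtain a model Hessian equal to the local curvature plus a diagonal penalty term. A Newton-type update then needs no more communication than a gradient update. Applied to (1), this principle makes the speed of the updates independent of the weights. What remains is to choose a penalty under which the coupling is well conditioned.

**Contributions:**

- We show that $O(\log n)$ penalized subproblems, each solved by curvature aided updates, yield a preconditioner with condition number $O(\log n)$. The only requirement is that two projections be bounded in a common diagonal norm (Theorem 1).
- We show that such a norm exists for every weighted graph and that the agents can compute it. This reduces (1) to polylogarithmically many products with $\ell_1$ routings, with no sparsification or elimination (Theorem 2).
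- We obtain round complexities that match the lower bounds of [7] and [8] up to polylogarithmic factors (Corollary 1).

The solver relies on two published theorems, stated as Facts 1 and 2. Other borrowed techniques are credited where they are used.

**Notation:** Inequalities between vectors are entrywise, $\circ$ is the entrywise product, and $|M|$ is the entrywise absolute value of $M$. For $S\succ0$ we write $\|v\|_S=\sqrt{v^\top Sv}$, and $\|M\|_S$ is the induced operator norm. The symbols $\tilde O$ and $\tilde\Omega$ hide powers of $\log n$. An event has high probability if it fails with probability at most $n^{-c}$, for a constant $c$ of our choice.

## II. Preliminaries

### A. Problem formulation

Problem (1) is invariant under adding a constant to $x$, so we fix $x_l=0$ at one agent $l$ and drop that coordinate. Orient the edges arbitrarily, and let $B\in\mathbb R^{m\times(n-1)}$ be the signed incidence matrix without column $l$. Define

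$$
W=\mathrm{diag}(w),\qquad R=W^{-1},\qquad L=B^\top WB\succ0 .
$$

The solution is $x^\star=L^{-1}b$. We call $x$ an *$\varepsilon$-solution* if $\|x-x^\star\|_L\le\varepsilon\|x^\star\|_L$.

With intermediate variables $z=Bx$, the objective becomes $\frac12z^\top Wz-b^\top x$. The multiplier $f$ of the constraint $z=Bx$ solves the classical flow problem

$$
\underset{f\in\mathbb R^m}{\text{minimize}}\quad \tfrac12\|f\|_R^2\qquad\text{s.t.}\quad B^\top f=b, \tag{2}
$$

whose Hessian $R$ is diagonal. Each edge variable is stored at the endpoints of its edge.

A *routing* is a matrix $Y$ with $B^\top Y=I$. The electrical routing and its associated projection are

$$
F=WBL^{-1},\qquad Q=FB^\top .
$$

Since $Fp$ solves (2) for the demand $p$, we have Thomson's principle:

$$
B^\top f=p\quad\Longrightarrow\quad \|f\|_R\ge\|Fp\|_R=\|p\|_{L^{-1}} . \tag{3}
$$

### B. Background on aggregation and oblivious routing

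In an *aggregation*, some edges are marked and every agent holds an $O(\log n)$-bit value. Each agent must learn an aggregate, such as the sum or the maximum, of the values in its component of the marked subgraph. Let $T_G\ge1$ be a number of rounds that suffices for this with high probability. The following bounds are known; see also [9], [10].

- On every network, $T_G=\tilde O(\sqrt n+D)$ [11].
- If $G$ excludes a fixed minor, $T_G=\tilde O(D)$ [12].
- If the unweighted topology is known in advance, $T_G=\tilde O(\mathrm{SQ}(G))$ [13].

We use the parameter $\mathrm{SQ}(G)$ only through the last bound and the lower bound of [8].

**Fact 1** (Rozhoň et al. [10]). *There is $\gamma=\mathrm{polylog}(n)$, $\gamma\ge1$, with the following property. Given polynomially bounded positive integer edge lengths $\ell$, the network can construct in $\tilde O(T_G)$ rounds a routing $Y$ such that, for every demand $p$,*

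$$
\ell^\top|Yp|\le\gamma\,\min\{\ell^\top|f| : B^\top f=p\}.
$$

*Each product with $Y$ or $Y^\top$ then takes $\tilde O(T_G)$ rounds.*

As usual, products are computed to a prescribed inverse-polynomial accuracy. Restoring or removing the coordinate of agent $l$ takes one more aggregation. Set $P=YB^\top$. Applying Fact 1 to the demand of a single edge gives

$$
|P|^\top\ell\le\gamma\,\ell . \tag{4}
$$

### C. Localization of electrical flows

The matrix $\Pi=W^{1/2}BL^{-1}B^\top W^{1/2}$ is an orthogonal projection, and $Q=W^{1/2}\Pi W^{-1/2}$. Its norm remains small when its signs are discarded.

**Fact 2** (Schild, Rao and Srivastava [14]). *There is $\beta=O(\log^2n)$, $\beta\ge1$, such that for every connected graph on $n$ nodes and all positive edge weights, the spectral norm of $|\Pi|$ is at most $\beta$.*

This theorem is also used in [7], where it serves to construct sparsifiers.

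## III. Algorithmic development

Let the weights lie in $[1,U]$, where $U\ge3m$ is an integer, and put $\kappa=4(\gamma+16\beta)$. Let $Y$ be a routing from Fact 1, let $P=YB^\top$, and let $S$ be diagonal. We call $(Y,S)$ *calibrated for $w$* if

$$
\|P\|_S\le\kappa,\qquad \|Q\|_S\le\kappa,\qquad \tfrac1{3U^2}I\preceq S\preceq3UI . \tag{5}
$$

The matrix $S$ need not approximate $R$: their entries may differ by polynomial factors in either direction. We first show how to use a calibrated pair, and then how to find one.

### A. Curvature aided updates

For a demand $p$ and a parameter $\rho>0$, we replace (2) by the unconstrained minimization of

$$
J_\rho(u;p)=\|u\|_R^2+\rho\|u\|_S^2+\rho\kappa^2\|Y(p-B^\top u)\|_S^2 . \tag{6}
$$

The minimizer solves $A_\rho u=\rho\kappa^2P^\top SYp$, where

$$
A_\rho=R+\rho S+\rho\kappa^2P^\top SP .
$$

Following the principle of [1], we keep the local curvature $R$ exactly and replace the penalty terms by a diagonal matrix:

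$$
H_\rho=R+\rho(1+\kappa^4)S,\qquad
u\leftarrow u-H_\rho^{-1}\big(A_\rho u-\rho\kappa^2P^\top SYp\big). \tag{7}
$$

Applying $H_\rho^{-1}$ takes one division at each edge.

**Lemma 1.** *If (5) holds, then $(1+\kappa^4)^{-1}H_\rho\preceq A_\rho\preceq H_\rho$ for every $\rho>0$.*

*Proof:* See Appendix A.

**Remark 1.** The ratio in Lemma 1 depends on neither $w$ nor $\rho$, because $H_\rho$ contains the exact curvature. If $H_\rho$ were a multiple of $S$, the corresponding bound would involve $\max_eR_{ee}/(\rho S_{ee})$. This quantity can be polynomially large for the values of $\rho$ used below.

### B. Penalty sweep

We solve (6) for a doubling sequence of parameters, and pass the unrouted demand from each stage to the next. Let

$$
\rho_k=\frac{2^k}{3\kappa^4U^2},\qquad K=\lceil\log_2(9\kappa^4U^4)\rceil,\qquad
C_k=\rho_k\kappa^2A_{\rho_k}^{-1}P^\top SY .
$$

Starting from $p^0=p$, define for $k=0,\dots,K-1$

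$$
u^k=C_kp^k,\qquad p^{k+1}=p^k-B^\top u^k, \tag{8}
$$

and set $Xp=\sum_{k<K}u^k+Yp^K$. Then $B^\top X=I$, so $X$ is a routing. Its transpose is evaluated by visiting the stages in reverse order:

$$
y^K=Y^\top z,\qquad y^k=y^{k+1}+C_k^\top(z-By^{k+1}),\qquad X^\top z=y^0 . \tag{9}
$$

Our approximation of $L^{-1}$ is

$$
Z=X^\top RX . \tag{10}
$$

**Remark 2.** Measuring unrouted demand through a routing, and recursing on the residual demand, are ideas from Sherman [15] and Kelner et al. [16]. There the routing is nearly optimal for the cost being minimized. Here $Y$ may be poor for the cost $\|\cdot\|_R$, and the bound on $\|Q\|_S$ replaces that hypothesis.

### C. Calibration

The classical Schur test turns entrywise inequalities into bounds of the form (5).

**Lemma 2.** *Suppose that $|M|\le N$ entrywise, and that positive vectors $\mu,\ell$ satisfy $N\mu\le a_1\mu$ and $N^\top\ell\le a_2\ell$. Then $\|M\|_S^2\le a_1a_2$ for $S=\mathrm{diag}(\ell_e/\mu_e)$.*

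*Proof:* See Appendix A.

We apply it to $N=|P|+|Q|$, choosing the ingredients in the following order.

1. Find lengths with $|Q|^\top\ell\le16\beta\ell$. These exist by Fact 2.
2. Construct $Y$ for those lengths. By (4), the same $\ell$ now controls both projections.
3. Find a matching vector $\mu$.

The agents can multiply by $P$ and $Q$, but not by $|P|$ and $|Q|$. We therefore use Indyk's Cauchy sketch [17]. Goranci et al. [18] combined this sketch with Fact 2 to build oblivious routings out of Laplacian solves. Our reduction runs in the opposite direction.

**Procedure** $\mathrm{Balance}(M_1,M_2,a,\Lambda)$. Set $\nu^0=\mathbf1$, $\delta=1/(2\Lambda)$ and $h=\lceil\log_2(2\Lambda)\rceil$. For $t=0,\dots,h-1$:

1. Draw vectors $\xi,\xi'$ with independent standard Cauchy entries. Compute $M_1(\nu^t\circ\xi)+M_2(\nu^t\circ\xi')$ with error at most $\delta$ in each entry.
2. Repeat this independently $q=\Theta(\log n)$ times, with $q$ odd. Let $g^t$ be the entrywise median of the absolute values of the results.
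3. Set $\nu^{t+1}=(g^t+\delta\mathbf1)/(4a)$.

Return $\sum_{t<h}\nu^t$, with every entry rounded up to an integer.

## IV. Distributed implementation

Calibration requires products with $Q$, and hence a solver for $L$. We break this circle by continuation in the weights. The algorithm starts from artificial weights $w^0$ for which a preconditioner is immediate, and moves toward $w$ by factors of at most two. Chains of this kind are familiar from spectral sparsification [19]. Below, $R_j$, $L_j$, $F_j$ and $Q_j$ are the matrices associated with $w^j$.

**Algorithm 1**

*Initialization:*

1. Construct $Y_0$ for unit lengths, and set $w^0=\mathrm{Balance}(Y_0B^\top,0,\gamma,m)$.
2. Let $Z_0=Y_0^\top R_0Y_0$ and $\chi_0=16\gamma^2$.

*Continuation, for $j=1,\dots,\lceil\log_2U\rceil$:*

3. Set $w_e^j=\min\{2w_e^{j-1},\max\{w_e^{j-1}/2,\,w_e\}\}$ on every edge.
4. Set $\ell=\mathrm{Balance}(Q_j^\top,0,\beta,U)$.
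5. Construct $Y_j$ for the lengths $\ell$.
6. Set $\mu=\mathrm{Balance}(Y_jB^\top,Q_j,\gamma+16\beta,U^2)$ and $S_j=\mathrm{diag}(\ell_e/\mu_e)$.
7. Let $Z_j$ be the matrix (10) for $(w^j,Y_j,S_j)$, and let $\chi_j=2(K+1)$.

*Solution, from $x^0=0$, for $t=0,\dots,\lceil\log_2(1/\varepsilon)\rceil-1$:*

8. Compute $d^t\approx L^{-1}\,2^t(b-Lx^t)$ to inverse-polynomial accuracy.
9. Send $d^t_i$ from each agent $i$ to its neighbors, and set $x^{t+1}=x^t+2^{-t}d^t$.

In steps 4 and 6, products with $L_j^{-1}$ use the iteration of Lemma 3 below, with preconditioner $Z_{j-1}/(2\chi_{j-1})$. Step 8 uses the last $Z_j/\chi_j$.

The matrix $Z_j$ is never formed. It is applied through (7)–(9), which involve only $w^j$, $Y_j$ and $S_j$. In particular, applying $Z_j$ does not call $Z_{j-1}$, so the costs of successive phases add.

## V. Analysis

### A. Preliminaries

**Assumption 1.** The graph is simple and connected, and the agents have distinct $O(\log n)$-bit identifiers. They know $n$, $m$ and an integer $U$ with $3m\le U\le n^{O(1)}$. The inputs are integers with $1\le w_e\le U$ and $|b_i|\le U$.

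For any real weights in $[1,U]$ we have $n^{-2}I\preceq L\preceq2nUI$. The lower bound follows by applying Cauchy–Schwarz along a path from each agent to agent $l$. Hence $L^{-1}$, $F$ and $Q$ have polynomially bounded norms. By (4), so do $P$ and $Y=PF$. Also, $K=O(\log n)$.

An *operation* is an exchange of $O(\log n)$ bits with neighbors, an aggregation, or a product with a routing from Fact 1 or its transpose. Each operation takes $\tilde O(T_G)$ rounds.

To account for finite precision, we say that a polynomially bounded matrix $M$ *has cost* $O(\mathcal C)$ if the following holds for every constant $c$. Given $v$ with $\|v\|_\infty\le n^c$, the agents can compute $Mv$ with error at most $n^{-c}$ in each entry, using $O(\mathcal C)$ operations. The hidden constant may depend on $c$.

The matrices $B$ and $Y$, their transposes, and locally known polynomially bounded diagonal matrices have cost $O(1)$. Costs add under sums and products of a constant number of matrices. Longer compositions need a stability argument, which we give in each case.

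**Lemma 3.** *Let $A,\hat Z\succ0$ have cost $O(\mathcal C)$ and satisfy $\chi^{-1}A^{-1}\preceq\hat Z\preceq A^{-1}$, with $\chi$ and $A^{-1}$ polynomially bounded. Then $A^{-1}$ has cost $O(\mathcal C\chi\log n)$, attained by the iteration $u\leftarrow u+\hat Z(v-Au)$.*

*Proof:* See Appendix A.

### B. Quality of the preconditioner

For a calibrated pair, define the Lyapunov function

$$
V_k(p)=\|p\|_{L^{-1}}^2+\rho_k\kappa^2\|Yp\|_S^2 .
$$

**Lemma 4.** *Suppose that (5) holds. For every $k<K$ and every vector $p^k$, the update (8) satisfies*

$$
\|u^k\|_R^2+V_{k+1}(p^{k+1})\le V_k(p^k).
$$

*Proof:* See Appendix B.

Although the penalty doubles, this inequality loses no constant factor. A constant loss per stage would accumulate to a polynomial loss over the sweep.

**Theorem 1.** *Let $w$ be any real weights in $[1,U]$, with $U$ as in Assumption 1, and let $(Y,S)$ be calibrated for $w$. Then the matrix (10) satisfies*

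$$
L^{-1}\preceq Z\preceq2(K+1)L^{-1},
$$

*and it has cost $O(\kappa^4\log^2n)$.*

*Proof:* See Appendix B.

### C. Round complexity

We call a norm $\|\cdot\|_*$ monotone if $0\le v\le v'$ implies $\|v\|_*\le\|v'\|_*$.

**Lemma 5.** *Let $M_1,M_2\in\mathbb R^{m\times m}$ have cost $O(\mathcal C)$, and put $N=|M_1|+|M_2|$. Let $a\ge1$ and the integer $\Lambda\ge1$ be polynomially bounded. Suppose that some monotone norm satisfies*

$$
\|v\|_\infty\le\|v\|_*\le\Lambda\|v\|_\infty,\qquad \|Nv\|_*\le a\|v\|_*\qquad\text{for all }v .
$$

*Then $\mathrm{Balance}(M_1,M_2,a,\Lambda)$ uses $O(\mathcal C\log^2n)$ operations. With high probability, its output $\mu$ has entries in $\{1,\dots,3\Lambda\}$ and satisfies $N\mu\le16a\mu$.*

*Proof:* See Appendix C.

**Theorem 2.** *Let Assumption 1 hold and let $\varepsilon\in(0,1/2]$. With high probability, Algorithm 1 returns an $\varepsilon$-solution of (1). It constructs $O(\log n)$ routings and uses*

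$$
O\big(\kappa^4\log^7n+\kappa^4\log^4n\,\log(1/\varepsilon)\big)
$$

*operations. Consequently, (1) can be solved in $\tilde O(T_G\log(1/\varepsilon))$ rounds.*

*Proof:* See Appendix C.

Substituting the bounds on $T_G$ from Section II-B gives the following.

**Corollary 1.** *Under Assumption 1, an $\varepsilon$-solution can be computed with high probability within the numbers of rounds listed in Table I.*

**Table I.** Rounds needed to solve (1). The upper bounds omit a factor $\log(1/\varepsilon)$. The lower bounds hold for $\varepsilon\le1/2$.

| Network | Earlier solvers | This paper | Lower bound |
|---|---|---|---|
| Arbitrary | $n^{o(1)}(\sqrt n+D)$ [7] | $\tilde O(\sqrt n+D)$ | $\tilde\Omega(\sqrt n+D)$ in the worst case [7] |
| Excluding a fixed minor | $n^{o(1)}D$ [8] | $\tilde O(D)$ | $\tilde\Omega(D)$ [8] |
| Arbitrary, known topology | $n^{o(1)}\mathrm{SQ}(G)$ [8] | $\tilde O(\mathrm{SQ}(G))$ | $\tilde\Omega(\mathrm{SQ}(G))$ on every $G$ [8] |

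**Remark 3.** Steps 1–7 do not depend on $b$, so one preprocessing serves all right-hand sides. The improvement also passes to methods that solve Laplacian systems on $G$ as a subroutine. One example is Newton's method for flow problems with separable convex costs [4], as long as the edge curvatures stay within polynomial factors of each other.

## VI. Conclusions

We have shown that a Laplacian system can be solved at the cost of polylogarithmically many aggregations, which removes the factor $n^{o(1)}$ from distributed Laplacian solving. Edge variables make the curvature free to use, and the localization of electrical flows supplies a norm in which a shortest-path routing handles the coupling. The result is a complexity bound: the power of $\log n$ is large and has not been optimized. The calibration is randomized, and a deterministic replacement remains open. For unknown topologies, any improvement in the cost of aggregation carries over directly through Theorem 2.

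## Appendix A

*Proof of Lemma 1:* By (5), $0\preceq P^\top SP\preceq\kappa^2S$. Therefore

$$
R+\rho S\preceq A_\rho\preceq H_\rho\preceq(1+\kappa^4)(R+\rho S).\qquad\blacksquare
$$

*Proof of Lemma 2:* By Cauchy–Schwarz,

$$
(Mf)_e^2\le(N\mu)_e\sum_{e'}N_{ee'}\frac{f_{e'}^2}{\mu_{e'}}\le a_1\mu_e\sum_{e'}N_{ee'}\frac{f_{e'}^2}{\mu_{e'}} .
$$

Multiplying by $\ell_e/\mu_e$ and summing over $e$ gives

$$
\|Mf\|_S^2\le a_1\sum_{e'}(N^\top\ell)_{e'}\frac{f_{e'}^2}{\mu_{e'}}\le a_1a_2\|f\|_S^2 .\qquad\blacksquare
$$

*Proof of Lemma 3:* The eigenvalues of $A^{1/2}\hat ZA^{1/2}$ lie in $[1/\chi,1]$, so $\|I-\hat ZA\|_A\le1-1/\chi$. Start from $u^0=0$, and suppose that each update is computed with error at most $\zeta$ in the $A$-norm. By induction,

$$
\|u^t-A^{-1}v\|_A\le(1-1/\chi)^t\|A^{-1}v\|_A+\chi\zeta .
$$

The $A$-norm is within polynomial factors of the maximum norm. Thus all iterates are polynomially bounded. Any inverse-polynomial accuracy is reached with $t=O(\chi\log n)$ and an inverse-polynomial $\zeta$, and each update then takes $O(\mathcal C)$ operations. $\blacksquare$

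## Appendix B

*Proof of Lemma 4:* Write $\rho=\rho_k$, $p=p^k$, $u=u^k$ and $p'=p^{k+1}$. We compare $u$ with the electrical flow $f=Fp$. Since $u$ minimizes the quadratic (6),

$$
J_\rho(f;p)=J_\rho(u;p)+\|f-u\|_{A_\rho}^2 . \tag{11}
$$

We bound the three terms separately.

First, $B^\top f=p$, so the last term of (6) vanishes at $f$. Moreover, $f=FB^\top Yp=QYp$. By (5),

$$
J_\rho(f;p)=\|p\|_{L^{-1}}^2+\rho\|QYp\|_S^2\le V_k(p).
$$

Second, by the definition of $p'$,

$$
J_\rho(u;p)\ge\|u\|_R^2+\rho\kappa^2\|Yp'\|_S^2 .
$$

Third, $B^\top(f-u)=p'$, and hence $P(f-u)=Yp'$. Using (3),

$$
\|f-u\|_{A_\rho}^2\ge\|f-u\|_R^2+\rho\kappa^2\|Yp'\|_S^2\ge\|p'\|_{L^{-1}}^2+\rho\kappa^2\|Yp'\|_S^2 .
$$

Substituting into (11) yields

$$
V_k(p)\ge\|u\|_R^2+\|p'\|_{L^{-1}}^2+2\rho\kappa^2\|Yp'\|_S^2 .
$$

Since $\rho_{k+1}=2\rho$, this is the claim. $\blacksquare$

*Proof of Theorem 1:* We prove (i) the spectral bounds and (ii) the cost.

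Part (i): We have $U^{-1}I\preceq R\preceq I$. The range of $S$ in (5) and the choice of $\rho_0$ and $K$ give

$$
\rho_0\kappa^4S\preceq R\preceq\rho_KS . \tag{12}
$$

Since $Yp=PFp$, the left inequality implies

$$
\rho_0\kappa^2\|Yp\|_S^2\le\rho_0\kappa^4\|Fp\|_S^2\le\|Fp\|_R^2=\|p\|_{L^{-1}}^2 .
$$

Thus $V_0(p)\le2\|p\|_{L^{-1}}^2$. The right inequality in (12) gives $\|Yp^K\|_R^2\le V_K(p^K)$. Summing Lemma 4 over $k$, we obtain

$$
\sum_{k<K}\|u^k\|_R^2+\|Yp^K\|_R^2\le2\|p\|_{L^{-1}}^2 .
$$

The flow $Xp$ is the sum of these $K+1$ flows. By Cauchy–Schwarz,

$$
p^\top Zp=\|Xp\|_R^2\le2(K+1)\|p\|_{L^{-1}}^2 .
$$

The bound $p^\top Zp\ge\|p\|_{L^{-1}}^2$ follows from (3), because $B^\top Xp=p$.

Part (ii): The matrices $A_{\rho_k}$ and $H_{\rho_k}^{-1}$ have cost $O(1)$, and $A_{\rho_k}^{-1}\preceq W$ is polynomially bounded. By Lemma 1, we may apply Lemma 3 with $\hat Z=H_{\rho_k}^{-1}$ and $\chi=1+\kappa^4$; its iteration is then the update (7). Hence $C_k$ and $C_k^\top$ have cost $O(\kappa^4\log n)$.

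It remains to show that errors grow only polynomially over the $K$ stages. Let $E_k=I-B^\top C_k$. Lemma 4 gives $V_{k+1}(E_kp)\le V_k(p)$ for all $p$. Each $V_k(p)$ is within polynomial factors of $\|p\|_2^2$, uniformly in $k\le K$. Therefore all products $E_kE_{k-1}\cdots E_i$ obey one polynomial norm bound.

The recursions (8) and (9) can be written as

$$
p^{k+1}=E_kp^k,\qquad y^k=E_k^\top y^{k+1}+C_k^\top z .
$$

An error made at one stage reaches a later stage through one of these products or its transpose. Consequently, all intermediate vectors are polynomially bounded, and errors of size $\zeta$ at each stage change $Xp$ or $X^\top z$ by at most $n^{O(1)}\zeta$. An inverse-polynomial $\zeta$ suffices. Thus $X$, $X^\top$ and $Z$ have cost $O(K\kappa^4\log n)=O(\kappa^4\log^2n)$. $\blacksquare$

## Appendix C

*Proof of Lemma 5:* Condition on $\nu^t$. By the stability of the Cauchy distribution, entry $e$ of an exact sketch is distributed as $(N\nu^t)_e\,\xi_0$, with $\xi_0$ standard Cauchy. Each of the events $|\xi_0|<1/2$ and $|\xi_0|>2$ has probability $\frac2\pi\arctan\frac12<0.3$. By Hoeffding's inequality, the median of $q$ absolute values is within a factor of two of $(N\nu^t)_e$, except with probability $2e^{-0.08q}$. Errors of size $\delta$ in the samples move the median by at most $\delta$.

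A union bound over the edges and iterations therefore gives, with high probability,

$$
\tfrac12N\nu^t-\delta\mathbf1\le g^t\le2N\nu^t+\delta\mathbf1 .
$$

By the definition of $\nu^{t+1}$, this implies

$$
N\nu^t\le8a\,\nu^{t+1},\qquad 0\le\nu^{t+1}\le\frac{N\nu^t+\delta\mathbf1}{2a}. \tag{13}
$$

The second relation gives $\|\nu^{t+1}\|_*\le\frac12\|\nu^t\|_*+\frac14$. Since $\|\nu^0\|_*\le\Lambda$, we obtain

$$
\|\nu^t\|_\infty\le\|\nu^t\|_*\le2^{-t}\Lambda+\tfrac12 . \tag{14}
$$

Because $\Pr(|\xi_0|>s)\le1/s$, all sampled Cauchy variables are polynomially bounded with high probability. Together with (14), applied inductively, this shows that every product has a polynomially bounded input. The accuracy $\delta$ is thus attained with $O(\mathcal C)$ operations per product, and there are $O(hq)=O(\log^2n)$ products.

Let $\bar\mu=\sum_{t<h}\nu^t$. By (14), $\nu^h\le\mathbf1=\nu^0$. Summing the first relation in (13) gives

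$$
N\bar\mu\le8a(\bar\mu-\nu^0+\nu^h)\le8a\bar\mu .
$$

Also, $1\le\bar\mu_e\le2\Lambda+h/2\le3\Lambda$. The rounded vector satisfies $\bar\mu\le\mu\le2\bar\mu$ and $\mu_e\le3\Lambda$. Hence $N\mu\le16a\mu$. $\blacksquare$

*Proof of Theorem 2:* There are $O(\log n)$ calls to Balance, each with fresh randomness. We verify the hypotheses of Lemma 5 for each call, assuming that the earlier calls succeeded, and conclude by a union bound. We show by induction that $w^j$ has entries in $[1,U]$ and that

$$
L_j^{-1}\preceq Z_j\preceq\chi_jL_j^{-1}. \tag{15}
$$

*Initialization.* Let $P_0=Y_0B^\top$. By (4), $|P_0|^\top\mathbf1\le\gamma\mathbf1$, so Lemma 5 applies with the $\ell_1$-norm and $\Lambda=m$. It gives $1\le w_e^0\le3m\le U$ and $|P_0|w^0\le16\gamma w^0$. Lemma 2 with $\ell=\mathbf1$ and $\mu=w^0$ yields $\|P_0\|_{R_0}\le4\gamma$. Since $Y_0p=P_0F_0p$, it follows from (3) that

$$
\|p\|_{L_0^{-1}}\le\|Y_0p\|_{R_0}\le4\gamma\|p\|_{L_0^{-1}} .
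$$

This is (15) for $j=0$. The matrix $Z_0$ has cost $O(1)$.

*Continuation.* Each $w_e^j$ lies between $w_e^{j-1}$ and $w_e$, and hence in $[1,U]$. Moreover, $\frac12L_{j-1}\preceq L_j\preceq2L_{j-1}$. By (15) for $j-1$,

$$
\frac1{4\chi_{j-1}}L_j^{-1}\preceq\frac{Z_{j-1}}{2\chi_{j-1}}\preceq L_j^{-1}.
$$

Lemma 3 shows that $L_j^{-1}$ has cost $O(\gamma^2\log n)$ when $j=1$. When $j>1$, it has cost $O(\kappa^4\log^4n)$, because $\chi_{j-1}=O(\log n)$ and Theorem 1 applies to $Z_{j-1}$. In both cases, $Q_j$ and $Q_j^\top$ have cost $O(\kappa^4\log^4n)$.

For step 4, let $W_j=\mathrm{diag}(w^j)$ and use the norm $\|v\|_*=\|W_j^{1/2}v\|_2$. It lies between $\|v\|_\infty$ and $\sqrt{mU}\|v\|_\infty\le U\|v\|_\infty$. If $\Pi_j$ is the projection of Section II-C for $w^j$, then

$$
|Q_j^\top|=W_j^{-1/2}\,|\Pi_j|\,W_j^{1/2}.
$$

By Fact 2, this matrix has norm at most $\beta$ with respect to $\|\cdot\|_*$. Lemma 5 gives integer lengths $\ell_e\in[1,3U]$ with $|Q_j|^\top\ell\le16\beta\ell$.

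Fact 1 therefore applies in step 5. Put $P_j=Y_jB^\top$, $N=|P_j|+|Q_j|$ and $a=\gamma+16\beta$. By (4),

$$
N^\top\ell\le a\ell .
$$

For step 6, use the norm $\|v\|_*=\ell^\top|v|$. It lies between $\|v\|_\infty$ and $3mU\|v\|_\infty\le U^2\|v\|_\infty$, and the last display shows that $\|Nv\|_*\le a\|v\|_*$. Lemma 5 gives $\mu_e\in[1,3U^2]$ and $N\mu\le16a\mu$. By Lemma 2,

$$
\|P_j\|_{S_j}\le4a=\kappa,\qquad\|Q_j\|_{S_j}\le\kappa .
$$

The diagonal entries of $S_j$ lie in $[1/(3U^2),3U]$. Thus $(Y_j,S_j)$ is calibrated for $w^j$, and Theorem 1 gives (15).

The ranges of $w^j$, $\ell$ and $S_j$ do not depend on $j$, so the required precision does not grow from phase to phase. Each phase constructs one routing and uses $O(\kappa^4\log^6n)$ operations. After $\lceil\log_2U\rceil$ phases, $w^j=w$. By Lemma 3 and Theorem 1, $L^{-1}$ then has cost $O(\kappa^4\log^4n)$.

*Solution.* If $b=0$, the agents output zero. Otherwise $\|b\|_{L^{-1}}\ge(2nU)^{-1/2}$, because $b$ is an integer vector. Let $r^t=b-Lx^t$. We claim that

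$$
\|r^t\|_{L^{-1}}\le2^{-t}\|b\|_{L^{-1}} .
$$

This holds for $t=0$. If it holds for $t$, then $2^tr^t$ is polynomially bounded. Step 8 can therefore compute a vector $d^t$ with $O(\log n)$-bit entries such that

$$
\|d^t-2^tL^{-1}r^t\|_L\le\tfrac12\|b\|_{L^{-1}} .
$$

After one exchange, each agent computes its entry of $r^{t+1}=r^t-2^{-t}Ld^t$ exactly. We have

$$
\|r^{t+1}\|_{L^{-1}}=2^{-t}\|2^tL^{-1}r^t-d^t\|_L\le2^{-t-1}\|b\|_{L^{-1}},
$$

which proves the claim. Since $\|r^t\|_{L^{-1}}=\|x^t-x^\star\|_L$ and $\|b\|_{L^{-1}}=\|x^\star\|_L$, the output is an $\varepsilon$-solution. Adding the costs of all phases and refinement steps gives the stated number of operations.

Finally, each operation and each routing construction takes $\tilde O(T_G)$ rounds, and $\kappa=\mathrm{polylog}(n)$. If $\log(1/\varepsilon)\le n^2$, there are polynomially many aggregations, so all of them succeed with high probability. Otherwise, the agents can collect the entire instance in $O(n^2)$ rounds and solve it locally, which is within the stated bound. $\blacksquare$
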